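\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem*{NNConjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[Bers' constants and surgeries of ribbon graphs]
{Bers' constants, lengths of pants decompositions and surgeries of ribbon graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic surface of genus $g$ has a pants
decomposition in which each geodesic has length $O\big((g\log g)^{6/7}\big)$
and the total length is $O\big(g^{3/2}\log g\big)$. In particular, Bers'
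constant grows sublinearly with the genus. The earlier upper bounds for these
two quantities were respectively linear and quadratic in $g$.

Buser conjectured that Bers' constant is of order $\sqrt g$. We do not reach
this bound for the longest curve, but we do reach it, up to a logarithmic
factor, for the average length of the curves. For Weil--Petersson random
surfaces we lower the exponent $6/7$ to $3/4$. The proofs are carried out on
ribbon graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main theorems}

\subsection{Pants decompositions and Bers' constant}

Fix an integer $g\ge2$ and denote by $\cM_g$ the moduli space of closed
oriented hyperbolic surfaces of genus $g$. A \textit{pants decomposition} of
$X\in\cM_g$ is a collection $\gamma=\{\gamma_1,\dots,\gamma_{3g-3}\}$ of
pairwise disjoint simple closed geodesics. We study the two quantities
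$$
\mathsf{B}_g=\sup_{X\in\cM_g}\ \min_\gamma\ \max_i\ \ell_X(\gamma_i)\,,
\qquad
\mathsf{T}_g=\sup_{X\in\cM_g}\ \min_\gamma\ \sum_i\ell_X(\gamma_i)\,,
$$
where $\ell_X$ is the hyperbolic length. L.~Bers~\cite{Bers} showed that they
are finite. The first of them is called \textit{Bers' constant}. It is the size
of the Fenchel--Nielsen boxes needed to cover the moduli space.

P.~Buser~\cite[Chapter~5]{Buser} proved the lower bound
$\mathsf{B}_g\ge\sqrt{6g}-2$ and an upper bound linear in $g$. He also proposed
the following.

\begin{NNConjecture}[P.~Buser]
One has $\mathsf{B}_g=O(\sqrt g)$.
\end{NNConjecture}

P.~Buser and M.~Sepp\"al\"a~\cite{BS} obtained $\mathsf{B}_g\le21(g-1)$, and
H.~Parlier~\cite{Parlier} obtained $\mathsf{B}_g\le4\pi(g-1)$. These bounds give
$\mathsf{T}_g=O(g^2)$. To our knowledge, neither order of growth has been
improved for general surfaces.

More is known for special families. F.~Balacheff and H.~Parlier~\cite{BP}
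proved the square root bound for punctured spheres and for hyperelliptic
surfaces. F.~Balacheff, H.~Parlier and S.~Sabourau~\cite{BPS} proved almost
linear bounds for the total length for hyperelliptic surfaces, and for surfaces
of fixed genus with many cusps.

\subsection{Frequencies of pants decompositions (after M.~Mirzakhani)}

Let $s_X(L,\gamma)$ be the number of geodesic multicurves on $X$ that have the
topological type of $\gamma$ and length at most $L$.
M.~Mirzakhani~\cite{Mirzakhani:counting} proved that, as $L\to+\infty$, this
number is asymptotic to $c(\gamma)L^{6g-6}$ times a factor depending only on
$X$. V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich~\cite{DGZZ} identified
the frequency $c(\gamma)$, up to an explicit factor, with the contribution of
the stable graph $\Gamma$ of $\gamma$ to the Masur--Veech volume, which they
computed by counting metric ribbon graphs.

Pants decompositions correspond to trivalent stable graphs with all vertices of
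genus zero. For them, and for $g\ge3$, the Weil--Petersson integral is
$$
\int_{\cM_g}s_X(L,\gamma)\,dX=c(\gamma)L^{6g-6}\,,
\qquad
c(\gamma)=\frac{1}{|\Aut(\Gamma)|\,(6g-6)!}\,.
$$
There are $g^{g}e^{O(g)}$ such graphs, and the volume of $\cM_g$ is
$g^{2g}e^{O(g)}$. So the mean number of pants decompositions of total length at
most $L$ is
$$
\big(L/g^{7/6}\big)^{6g-6}\,e^{O(g)}\,.
$$
This is the computation behind the theorem of L.~Guth, H.~Parlier and
R.~Young~\cite{GPY}: for any $\varepsilon>0$, a Weil--Petersson random surface
has no pants decomposition of total length less than $g^{7/6-\varepsilon}$, with
probability tending to one.

Neither the asymptotic formula nor the mean value gives an upper bound for the
length at which the first pants decomposition appears on a given surface. This
is the question we address.

\subsection{Bounds for the lengths of pants decompositions}

\begin{Theorem}
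\label{th:main}
There is an absolute constant $C$ such that every closed hyperbolic surface $X$
of genus $g\ge2$ has a pants decomposition
$\{\gamma_1,\dots,\gamma_{3g-3}\}$ satisfying both
\begin{equation}
\label{eq:main}
\max_i\ell_X(\gamma_i)\le C\,(g\log g)^{6/7}
\qquad\text{and}\qquad
\sum_i\ell_X(\gamma_i)\le C\,g^{3/2}\log g\,.
\end{equation}
\end{Theorem}

Theorem~\ref{th:main} is proved in Section~\ref{ss:hyperbolic}, using
Theorem~\ref{th:ribbon} below. Combining it with the lower bounds quoted above,
we get the following.

\begin{Corollary}
For any $\varepsilon>0$ and all sufficiently large $g$,
$$
\sqrt{6g}-2\le\mathsf{B}_g\le C\,(g\log g)^{6/7}\,,
\qquad
g^{7/6-\varepsilon}\le\mathsf{T}_g\le C\,g^{3/2}\log g\,.
$$
\end{Corollary}

\begin{Remark}
Buser's conjecture itself is not proved here, and we have no reason to think
that the exponent $6/7$ is optimal. The second inequality in~\eqref{eq:main}
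does show that the curves have \textit{average} length $O(\sqrt g\log g)$. Thus
the bound $\mathsf{T}_g=O(g^{3/2})$, which the conjecture would imply, holds up
to a factor $\log g$.
\end{Remark}

For surfaces without bottlenecks the method gives a better exponent.

\begin{Theorem}
\label{th:cheeger}
Let $\iota,\eta>0$. If $X\in\cM_g$ has systole at least $\iota$ and Cheeger
constant at least $\eta$, then it has a pants decomposition with all curves of
length at most $C\,(g\log g)^{3/4}$ and of total length at most
$C\,g^{3/2}\log g$. Here $C$ depends only on $\iota$ and $\eta$.
\end{Theorem}

Theorem~\ref{th:cheeger} is proved in Section~\ref{ss:cheeger}.
M.~Mirzakhani~\cite{Mirzakhani:random} showed that, for a suitable fixed $\eta$
and any small $\iota$, a Weil--Petersson random surface satisfies these
hypotheses with probability $1-O(\iota^2)-o(1)$. Hence, for any
$\varepsilon>0$, such a surface has a pants decomposition with all curves
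shorter than $g^{3/4+\varepsilon}$, with probability tending to one.

\subsection{Ribbon graphs and their decompositions}

By a \textit{ribbon graph} we mean a finite graph with a cyclic order on the
half-edges at each vertex. We allow loops, multiple edges and several connected
components. Replacing the vertices of a ribbon graph $G$ by discs and the edges
by bands gives a compact oriented surface $\Sigma(G)$. Its boundary components
are the \textit{faces} of $G$. Along a face, \textit{sides} of edges alternate
with \textit{corners} at vertices. The \textit{length of a face} is its number
of sides. The \textit{length of a closed curve} in $\Sigma(G)$ is the least
number of edges in a closed walk of $G$ homotopic to it.

A \textit{decomposition} of a compact oriented surface is a finite family of
disjoint simple closed curves that includes all boundary components and cuts
the surface into spheres with one, two or three holes.

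\begin{Theorem}
\label{th:ribbon}
Let $n\ge2$, and let $G$ be a ribbon graph with at most $n$ vertices in which
all degrees and all lengths of faces are at most $6$. Then $\Sigma(G)$ has a
decomposition whose curves have length $O\big((n\log n)^{6/7}\big)$ each and
total length $O\big(n^{3/2}\log n\big)$.
\end{Theorem}

Theorem~\ref{th:ribbon} is proved in Section~\ref{ss:proof:ribbon}. Except in
Section~\ref{ss:cheeger}, all implied constants are absolute.

\begin{Remark}
The same two bounds follow for the pants decompositions of any closed oriented
surface of genus $g\ge2$ glued from $n$ triangles, with lengths counted in
edges; see Lemma~\ref{lm:reduction}. In this setting \'E.~Colin de Verdi\`ere,
A.~Hubard and A.~de~Mesmay~\cite{CHM} obtained total length
$O(g^{3/2}n^{1/2})$. Our bound is smaller when $g\gg(n\log n)^{2/3}$.
\end{Remark}

\noindent\textbf{Idea of the proof.}
Removing the edges of $G$ one at a time produces a decomposition, whose curves
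are the faces of the intermediate graphs. This gives the linear and quadratic
bounds. We improve on it in two ways.

First, the Erd\H{o}s--Szekeres theorem finds, among any $t$ edges lying on one
face, about $\sqrt t$ edges in a particularly simple position. These can be
removed together for roughly the price of one. This controls the total length.

Second, we keep the faces short. We divide them into $k$ groups and remove at
once all the edges between two groups. This may create one long face, which we
split by cutting the graph along a few paths. Only about $k^2$ such repairs are
needed, however large the graph is. When the graph is an expander, a small
subgraph set aside in advance supplies all the paths. An arbitrary graph falls
into weak expanders after the removal of few edges.

Three of the tools are borrowed from the theory of graph algorithms: expander
decompositions (see~\cite{KVV}), the greedy construction of disjoint paths in
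expanders (see~\cite{PU}), and the sparsification theorem of~\cite{BSS}. The
treatment of planar surfaces in Lemma~\ref{lm:planar} follows the idea
of~\cite{BPS} of lining up the holes along a path and halving repeatedly.

\subsection{Structure of the paper}

In Section~\ref{s:surgeries} we describe three surgeries of ribbon graphs and
deduce Theorem~\ref{th:main} from Theorem~\ref{th:ribbon}. In
Section~\ref{s:removal} we estimate the cost of removing a prescribed set of
edges. In Section~\ref{s:expanders} we treat expanders and prove
Theorems~\ref{th:ribbon} and~\ref{th:cheeger}.

\section{Surgeries of ribbon graphs and reduction to the combinatorial problem}
\label{s:surgeries}

\subsection{Three surgeries}
\label{ss:surgeries}

Each surgery turns a ribbon graph $H$ into a ribbon graph $H'$ and comes with an
embedding $\Sigma(H')\subset\Sigma(H)$. Up to homotopy, the embedding sends
vertices to vertices and edges to edges. A curve in $\Sigma(H')$ is therefore no
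longer in $H$ than it is in $H'$.

We say that we \textit{pass from $H$ to $H'$ using a family of curves} if this
family is a decomposition of the closure of $\Sigma(H)\setminus\Sigma(H')$.
Passages can be composed. If we pass from $G$ to a graph without edges, whose
surface is a union of discs, then the curves used and the faces of $G$ together
form a decomposition of $\Sigma(G)$.
\medskip

\noindent\textbf{Pruning.}
Erasing a vertex of degree one together with its edge does not change the
surface, and uses no curves. Pruning as long as possible leaves the
\textit{core} of the graph. The edges of the core are those of the largest
subgraph in which all degrees are at least two.
\medskip

\noindent\textbf{Removing edges.}
Let $T$ be a set of edges of $H$. Take the faces that contain a side of an edge
of $T$; we call them \textit{adjacent} to $T$. Add an arc across the band of
each edge of $T$, and take a regular neighborhood of this union. The complement
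of the neighborhood is $\Sigma(H-T)$.

The neighborhood itself is the surface of a ribbon graph $K(H,T)$, defined as
follows. Each adjacent face gives a cycle, with one vertex for each corner and
one edge for each side. Each $e\in T$ gives a \textit{chord}, which joins the
initial corners of the two sides of $e$, the faces being oriented as the
boundary of $\Sigma(H)$. These two corners lie at opposite ends of $e$, so every
edge of $K(H,T)$ is homotopic to an edge of $H$. Different chords have different
endpoints.

Thus any decomposition of $\Sigma(K(H,T))$ lets us pass from $H$ to $H-T$. The
faces not adjacent to $T$ are unchanged. The new faces are made of sides that
belonged to faces adjacent to $T$.
\medskip

\noindent\textbf{Cutting along a path.}
Take two distinct corners of the same face and a simple path of $H$ joining
their vertices. If the vertices coincide, the path is trivial. Cut $\Sigma(H)$
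along an arc that starts at the first corner, follows the path and ends at the
second corner. We get the surface of a ribbon graph $H'$, in which each vertex
and each edge of the path is replaced by two copies. At each vertex of $H'$,
distinct half-edges come from distinct half-edges of $H$.

Suppose that the face has length $f$, that the corners divide it into parts with
$a$ and $f-a$ sides, and that the path has $m$ edges. Then the face is replaced
by two faces, of lengths
\begin{equation}
\label{eq:cut}
a+m\qquad\text{and}\qquad f-a+m\,.
\end{equation}
All other faces keep their lengths. A regular neighborhood of the old face and
the arc is a sphere with three holes. So we pass from $H$ to $H'$ using three
curves: the old face and the two new ones.

\subsection{From ribbon graphs to hyperbolic surfaces}
\label{ss:hyperbolic}

\begin{Lemma}
\label{lm:reduction}
Let $G_0$ be a graph with $m$ edges and no isolated vertices, embedded in a
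closed oriented surface $S$ of genus at least two. Suppose that its
complementary regions are discs and annuli and that its faces have length at
most $3$. Then $S$ has a pants decomposition whose curves have length
$O\big((m\log m)^{6/7}\big)$ each and total length $O\big(m^{3/2}\log m\big)$,
lengths being counted in edges of $G_0$.
\end{Lemma}

\begin{proof}
Replace each vertex of degree $d>6$ by a small $d$-gon, with one of the old
half-edges attached at each vertex, and triangulate this polygon in a zigzag.
The new vertices have degree at most $5$, and each old face at most doubles in
length. The resulting graph $G$ has at most $2m$ vertices and satisfies the
hypotheses of Theorem~\ref{th:ribbon}. Collapsing the polygons sends each edge
of $G$ to an edge or a vertex of $G_0$.

The decomposition of $\Sigma(G)$ given by Theorem~\ref{th:ribbon} cuts $S$ into
spheres with at most three holes. Discard its null-homotopic curves. This only
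fills holes in the pieces lying outside the maximal discs that these curves
bound, so the remaining pieces are spheres with two or three holes. Keeping one
curve from each isotopy class, we get a pants decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\cite[Theorem~4.5.2]{Buser}, the surface $X$ can be cut into pieces of area
at least $0.19$ with geodesic sides of length at most $\log4$. Each piece is
either a triangle, or an annulus bounded by a closed geodesic on one side and by
two geodesic arcs on the other. The annular pieces are glued in pairs along the
closed geodesics. The remaining sides form a graph $G_0$ with $O(g)$ edges, to
which Lemma~\ref{lm:reduction} applies. Replacing each curve by the geodesic in
its homotopy class gives~\eqref{eq:main}.
\end{proof}

\section{The cost of removing a set of edges}
\label{s:removal}

In this section we prove the following estimate.

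\begin{Proposition}
\label{pr:removal}
Let $T$ be a set of $t\ge1$ edges of a ribbon graph $H$, and suppose that the
faces adjacent to $T$ have total length at most $L$. Then one can pass from $H$
to $H-T$ using curves of length $O(L)$ each and of total length
$O\big(L\sqrt t\,\log L\big)$.
\end{Proposition}

\subsection{Planar surfaces}

\begin{Lemma}
\label{lm:planar}
Let $K$ be a ribbon graph with $m$ edges, all of whose components have genus
zero. Then $\Sigma(K)$ has a decomposition whose curves have length at most $6m$
each and total length $O\big(m\log(m+1)\big)$.
\end{Lemma}

\begin{proof}
We may assume that $K$ is connected and that $m\ge1$. It then has $r\le m+1$
faces. Let $\beta$ be the boundary of a thin neighborhood of a spanning tree.
This curve lies in the interior of $\Sigma(K)$, follows at most $2m$ edges, and
passes by every corner. Choose one corner on each face, and join the face to
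$\beta$ by a small arc at that corner. Number the faces $c_1,\dots,c_r$ in the
order in which $\beta$ meets these arcs.

For an interval $I\subset\{1,\dots,r\}$, let $\beta_I$ be the part of $\beta$
running from the first to the last of the arcs indexed by $I$. Let $N_I$ be the
union of $\beta_I$, of these arcs, and of the faces $c_i$ with $i\in I$. A
regular neighborhood of $N_I$ has a single boundary curve $\gamma_I$ in the
interior of $\Sigma(K)$. Its length is at most twice the number of edges
followed by $\beta_I$, plus the total length of the faces $c_i$, $i\in I$.
Disjoint intervals give disjoint sets $N_I$.

Divide $\{1,\dots,r\}$ into two intervals as evenly as possible, and continue
until all intervals are singletons. Choose the neighborhoods of the
corresponding sets $N_I$ to be nested. If $I$ is divided into $I'$ and $I''$,
then $\gamma_I$, $\gamma_{I'}$ and $\gamma_{I''}$ bound a sphere with three
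holes. The curves $\gamma_{\{i\}}$ and $c_i$ bound an annulus. The curve
$\gamma_{\{1,\dots,r\}}$ bounds a disc, because the genus is zero. So the curves
$\gamma_I$ and the faces form a decomposition.

The intervals of one generation are disjoint, so their curves have total length
at most $4m+2m$. There are at most $1+\lceil\log_2r\rceil$ generations.
\end{proof}

\subsection{Monotone families of chords}

A set of chords attached to one side of a cycle determines a ribbon graph. Two
chords \textit{cross} if their endpoints alternate along the cycle.

\begin{Lemma}
\label{lm:chords}
Consider a cycle with $t\ge1$ chords that have distinct endpoints. One can
select at least $\sqrt t/2$ chords so that the ribbon graph $K$ formed by the
cycle and the selected chords has the following property. It contains a
(possibly empty) family of vertex-disjoint simple cycles such that cutting
$\Sigma(K)$ along them gives a surface of genus zero.
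\end{Lemma}

\begin{proof}
Number the vertices consecutively along the cycle. Write the chords as pairs
$x_i<y_i$, with $x_1<x_2<\cdots$. By the Erd\H{o}s--Szekeres theorem~\cite{ES},
the sequence $(y_i)$ has a monotone subsequence with at least $\sqrt t$ terms.
Keep only the corresponding chords, and renumber them.

We first select at least half of these chords and divide them into
\textit{blocks}, so that two selected chords cross if and only if they belong to
the same block.

If the $y_i$ decrease, the chords are nested. We select all of them and make
each one a block.

Suppose that the $y_i$ increase. Let the first block consist of the chords with
$x_i<y_1$. Remove them and form the subsequent blocks by the same rule. The
chords in each block cross pairwise. If three consecutive blocks begin with the
chords $i$, $i'$ and $i''$, then all endpoints in the first of these blocks
precede $y_{i'}$, and $y_{i'}<x_{i''}$. Hence blocks whose numbers have the same
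parity occupy disjoint intervals. We select the odd-numbered blocks or the
even-numbered blocks, whichever contain more chords.

Fill in the boundary component of $\Sigma(K)$ that runs along the cycle on the
side without chords. We get a disc with bands. Its first homology modulo $2$ has
the selected chords as a basis, and the intersection number of two chords is $1$
exactly when they cross. The genus is half the rank of this form. The form is
alternating and block diagonal, so if the blocks have sizes $t_1,t_2,\dots$, the
genus is at most $\sum_j\lfloor t_j/2\rfloor$.

In each block, group the chords into consecutive pairs, leaving the last one out
if their number is odd. A pair of chords $i$, $i+1$, together with the segments
$[x_i,x_{i+1}]$ and $[y_i,y_{i+1}]$, forms a simple cycle. We obtain
$\sum_j\lfloor t_j/2\rfloor$ cycles, and they are vertex-disjoint.

The homology class of such a cycle is the sum of its two chords. It has
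intersection number $1$ with each of these two chords and $0$ with all other
chords. So the classes of the cycles are linearly independent modulo the kernel
of the intersection form. Cutting along the cycles therefore leaves the surface
connected, and each cut lowers the genus by one. The final genus is zero.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:removal}}

We remove the edges of $T$ in rounds. At any moment the faces adjacent to the
remaining edges of $T$ have total length at most $L$, since they are made of
sides of the faces that were adjacent to $T$ at the start. Also $2t\le L$. Hence
every graph $K(\cdot,\cdot)$ occurring below has at most $2L$ edges.

Suppose that $t'$ edges of $T$ remain in the current graph $H'$. A round has two
steps.

\textit{First step.} Form the graph whose vertices are the faces of $H'$ and
whose edges are the remaining edges of $T$, each joining the faces that contain
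its two sides. Let $T_1$ be the edge set of a maximal forest in this graph. Each
component of $\Sigma(K(H',T_1))$ consists of annuli joined by bands in the
pattern of a tree, so it has genus zero. We pass to $H'-T_1$ by
Lemma~\ref{lm:planar}. The faces in each tree of the forest merge into a single
face. After this step, each remaining edge of $T$ has both of its sides on one
face.

\textit{Second step.} Let $t_c$ be the number of remaining edges of $T$ on the
face $c$. Apply Lemma~\ref{lm:chords} to each face with $t_c\ge1$, and let $T_2$
be the set of all selected edges. Cut $K(H'-T_1,T_2)$ along the cycles given by
that lemma. This doubles the edges of the cycles, and yields a ribbon graph of
genus zero with at most $4L$ edges. Lemma~\ref{lm:planar} decomposes its
surface, and hence decomposes $\Sigma(K(H'-T_1,T_2))$. In this way we pass to
$H'-T_1-T_2$.

One round uses curves of length $O(L)$ and of total length $O(L\log L)$. The
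number of edges it removes is at least
$$
|T_1|+\frac12\sum_c\sqrt{t_c}\ \ge\ |T_1|+\frac12\sqrt{t'-|T_1|}\ \ge\
\frac12\sqrt{t'}\,.
$$
So $\sqrt{t'}$ decreases by at least $1/4$ in every round, and there are at most
$4\sqrt t$ rounds. Proposition~\ref{pr:removal} is proved.

\section{Expanders and proofs of the main theorems}
\label{s:expanders}

A graph is a \textit{$\phi$-expander} if every set $U$ containing at most half
of the vertices is joined to its complement by at least $\phi|U|$ edges.
Throughout this section $n\ge2$ and $\lambda=\log n$.

\begin{Proposition}
\label{pr:expander}
There is an absolute constant $A$ with the following property. Let
$0<\phi\le1$ and $w>0$ satisfy
\begin{equation}
\label{eq:hypothesis}
w^4\phi^3\ge A\,n^3\lambda^3\,.
\end{equation}
Let $H$ be a ribbon graph with $v\le n$ vertices, all of degree at most $6$.
Suppose that $H$ is a $\phi$-expander and that its faces have length at most
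$w$. Then one can pass from $H$ to a graph without edges using curves of length
$O(w)$ each and of total length $O\big(v^{3/2}\lambda\big)$.
\end{Proposition}

The proof occupies Sections~\ref{ss:clusters}--\ref{ss:proof:expander}. If
$v\le w$, it suffices to apply Proposition~\ref{pr:removal} to the set of all
edges. So we assume that $v>w$.

\subsection{Clusters and links}
\label{ss:clusters}

We use the following consequence of~\cite[Theorem~1.1]{BSS}, obtained by taking
$d=4$ there.

\begin{NNTheorem}[J.~Batson, D.~Spielman, N.~Srivastava]
In any graph on $p$ vertices with positive edge weights, one can choose at most
$4p$ edges and give them new positive weights so that the following holds. For
every set of vertices, the new weight of the chosen edges leaving the set is
between $1$ and $9$ times the original weight of all edges leaving it.
\end{NNTheorem}

\begin{Lemma}
\label{lm:clusters}
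Let $s$ be an integer with $1\le s\le v$. The vertices of $H$ can be partitioned
into \emph{clusters}, each having between $s$ and $7s$ vertices, and there is a
subgraph $F\subset H$ with the following properties.
\begin{enumerate}
\item[(a)] The graph $F$ consists of a spanning tree of each cluster and of some
edges between distinct clusters, called \emph{links}.
\item[(b)] The core of $F$ has $O\big(v\lambda/(\phi s)\big)$ edges.
\item[(c)] Any family $\cA$ of clusters containing at most $v/2$ vertices in
total is joined by links to at least $\phi|\cA|/378$ clusters outside $\cA$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A ball in $H$ with at most $v/2$ vertices grows by a factor of at least
$1+\phi/6$ when its radius increases by one. So $H$ has diameter
$O(\lambda/\phi)$, and a breadth-first spanning tree of $H$ also has diameter
$D=O(\lambda/\phi)$.

As long as this rooted tree has at least $s$ vertices, choose a lowest vertex
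with at least $s$ descendants, counting the vertex itself. Detach these
descendants as a cluster; there are at most $6s$ of them. If some vertices
remain at the end, there are fewer than $s$ of them, and we add them to the last
cluster, to which they are adjacent. We get $p\le v/s$ clusters, each spanned by
a tree of diameter at most $D$.

Form the graph on the set of clusters in which the weight of a pair is the
number of edges of $H$ between the two clusters. Apply the theorem above to it.
For each of the at most $4p$ chosen pairs, take one edge of $H$ between the two
clusters as a link. This defines $F$ and gives~(a).

In each cluster, the core of $F$ lies in the subtree spanned by the endpoints of
links. There are at most $8p$ such endpoints, so the core has at most $8pD+4p$
edges. This gives~(b).

For a family $\cA$ as in~(c), the new weight of the chosen pairs leaving $\cA$ is
at least $\phi s|\cA|$. The new weight of the chosen pairs at any single cluster
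is at most $9\cdot6\cdot7s=378s$. This gives~(c).
\end{proof}

\begin{Lemma}
\label{lm:chain}
There is an integer $h=O(\lambda/\phi)$, depending only on $n$ and $\phi$, with
the following property. Suppose that at most $z$ clusters are declared
forbidden, where $z\ge1$. Let $\cA$ and $\cA'$ be two families of clusters, none
of them forbidden, each with at least $800z/\phi$ members. Then there is a chain
of at most $h$ distinct clusters, none of them forbidden, that starts in $\cA$,
ends in $\cA'$, and has consecutive clusters joined by links.
\end{Lemma}

\begin{proof}
Put $\cA_0=\cA$. Obtain $\cA_{j+1}$ from $\cA_j$ by adding all clusters that are
not forbidden and are joined to $\cA_j$ by a link. While $\cA_j$ contains at most
$v/2$ vertices, Lemma~\ref{lm:clusters}(c) gives
$$
|\cA_{j+1}|\ \ge\ |\cA_j|+\frac{\phi|\cA_j|}{378}-z\ \ge\
\Big(1+\frac{\phi}{800}\Big)|\cA_j|\,.
$$
After $O(\lambda/\phi)$ steps the family therefore contains more than $v/2$
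vertices. The same is true starting from $\cA'$. The two enlarged families then
share a cluster, and a shortest chain has the required properties.
\end{proof}

\subsection{Splitting a long face}

Set
$$
k=\Big\lceil\frac{17v}{w}\Big\rceil\,,\qquad
b=k^2\lceil\log(4v)\rceil\,,\qquad
z=7bh\,,\qquad
s=\Big\lceil\frac{v\lambda}{\phi w}\Big\rceil\,.
$$
Since $v>w$, we have $z=O\big(v^2\lambda^2/(\phi w^2)\big)$ and
$s=O\big(v\lambda/(\phi w)\big)$. By~\eqref{eq:hypothesis},
$$
zs=O\Big(\frac{v^3\lambda^3}{\phi^2w^3}\Big)=O\Big(\frac{\phi w}{A}\Big)\,.
$$
We fix the absolute constant $A\ge1$ so large that
\begin{equation}
\label{eq:small}
zs\le10^{-6}\phi w\,.
\end{equation}
In particular $s\le v$ and $w\ge10^6$. Apply Lemma~\ref{lm:clusters} with this
value of $s$. By part~(b),
\begin{equation}
\label{eq:core}
\text{the core of $F$ has $O(w)$ edges.}
\end{equation}

Call the edges of $H$ outside $F$ \textit{free}. We shall modify $H$ only by
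removing free edges and by making \textit{admissible cuts}. A cut is admissible
if it follows a path in $F$ that meets at most $h$ clusters, none of which was
met by an earlier cut. We call a cluster \textit{spoiled} once a cut has met it.

The trees of the unspoiled clusters, and the links between these clusters, are
intact in the current graph. The paths of the cuts are vertex-disjoint, so each
vertex and each edge of $H$ is doubled at most once, and no free edge is ever
doubled. In particular, the current graph has at most $3v+v$ edges, and its
faces have total length at most $8v$.

\begin{Lemma}
\label{lm:split}
Suppose that fewer than $7b$ cuts have been made and that the current graph has
a face of length $f>w$. Then an admissible cut replaces this face by two faces
of length at most $3f/4$ each.
\end{Lemma}

\begin{proof}
At most $z$ clusters are spoiled. Each vertex of $H$ gives rise to at most $8$
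corners of the current graph, so at most $56zs$ corners lie in spoiled clusters.
An unspoiled cluster has at most $42s$ corners.

Number the corners of the face from $0$ to $f-1$. Consider the two intervals of
$\lfloor f/8\rfloor$ consecutive corners that begin at $0$ and at
$\lfloor f/2\rfloor$. Each has at least $w/9$ corners. By~\eqref{eq:small}, the
number of unspoiled clusters met by each interval is at least
$$
\frac{w/9-56zs}{42s}\ \ge\ \frac{w}{420s}\ \ge\ \frac{800z}{\phi}\,.
$$

Apply Lemma~\ref{lm:chain} to these two families, with the spoiled clusters
forbidden. Following the cluster trees and the links along the resulting chain,
we get a simple path in $F$ from a corner of the first interval to a corner of
the second. The cut along this path is admissible. The path has at most
$7sh\le zs\le f/10$ edges. By~\eqref{eq:cut}, each of the two new faces has
length at most
$$
\frac f2+\frac f8+1+\frac f{10}\ \le\ \frac{3f}4\,.
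\qedhere
$$
\end{proof}

\subsection{Proof of Proposition~\ref{pr:expander}}
\label{ss:proof:expander}

We remove the free edges in stages. At the beginning of each stage all faces
have length at most $w$. This holds at the start by hypothesis.
\medskip

\noindent\textbf{One stage.}
Divide the faces into as few groups as possible, subject to each group having
total length at most $w$. Any two groups together have length greater than $w$.
So there are at most $16v/w+1\le k$ groups.

Each free edge determines an unordered pair of groups, possibly equal, namely
those containing its two sides. Some pair accounts for a fraction at least
$1/k^2$ of the remaining free edges. Let $T$ be the set of all free edges that
determine this pair. The faces adjacent to $T$ have total length at most $2w$.
Remove $T$ by Proposition~\ref{pr:removal}.

The new faces have total length at most $2w$. So at most one of them is longer
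than $w$, and its length is at most $2w$. Apply Lemma~\ref{lm:split} repeatedly
until no face is longer than $w$. Since $2\cdot(3/4)^3<1$, this takes at most
$1+2+4=7$ cuts. The stage is now complete.

Initially there are at most $3v$ free edges. After $jk^2$ stages at most
\begin{equation}
\label{eq:decay}
3v\,(1-1/k^2)^{jk^2}\le3ve^{-j}
\end{equation}
of them remain. So the process ends after at most $b$ stages. It makes at most
$7b$ cuts, which justifies every application of Lemma~\ref{lm:split}.
\medskip

\noindent\textbf{The remaining graph.}
When no free edges are left, the current graph $F'$ is obtained from $F$ by
cutting along vertex-disjoint paths. The natural map $F'\to F$ is at most
two-to-one on edges, and is injective on the half-edges at each vertex. The
image of a subgraph with all degrees at least two is therefore a subgraph of the
same kind. So the edges of the core of $F'$ are mapped to edges of the core of
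$F$. By~\eqref{eq:core}, the core of $F'$ has $O(w)$ edges.

Prune $F'$ down to its core, and remove all edges of the core by
Proposition~\ref{pr:removal}. We have passed from $H$ to a graph without edges.
\medskip

\noindent\textbf{Lengths of the curves.}
Every application of Proposition~\ref{pr:removal} had $L=O(w)$. Every face
involved in a cut had length at most $2w$. So all curves used have length
$O(w)$. It remains to add up the lengths.

Divide the stages into consecutive runs of $k^2$ stages, numbered
$j=0,1,2,\dots$, and let $t_i$ be the number of edges removed at stage $i$.
By~\eqref{eq:decay} and the Cauchy--Schwarz inequality, the sum of $\sqrt{t_i}$
over the run $j$ is at most $k\sqrt{3v}\,e^{-j/2}$. The removals during all
stages therefore contribute
$$
O\Big(w\lambda\sum_i\sqrt{t_i}\Big)=O\big(w\lambda k\sqrt v\big)
=O\big(v^{3/2}\lambda\big)\,.
$$

The cuts contribute $O(bw)=O(v^2\lambda/w)$. This is
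$O\big(v^{3/2}\lambda\big)$, because~\eqref{eq:hypothesis} implies
$w\ge\sqrt v$. The removal of the core contributes
$O\big(w^{3/2}\lambda\big)=O\big(v^{3/2}\lambda\big)$.
Proposition~\ref{pr:expander} is proved.

\subsection{Proof of Theorem~\ref{th:ribbon}}
\label{ss:proof:ribbon}

Put
$$
w=A'(n\lambda)^{6/7}\,,\qquad\phi=\frac{w}{12\,n\log_2n}\,,
$$
where the absolute constant $A'\ge6$ is large enough
for~\eqref{eq:hypothesis} to hold. Such a constant exists, because $w^4\phi^3$ is
a fixed multiple of $w^7/(n\lambda)^3$. If $w>n$, we apply
Proposition~\ref{pr:removal} to the set of all edges of $G$. So assume that
$w\le n$; then $\phi\le1$.

We first break $G$ into expanders. Suppose that some connected component is not
a $\phi$-expander. Choose a set $U$ of at most half of its vertices that is
joined to the other vertices of the component by fewer than $\phi|U|$ edges.
Delete these edges, and charge $\phi$ to each vertex of $U$. Repeat as long as
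possible.

Each time a vertex is charged, the size of its component is at least halved. So
the set $T$ of all deleted edges satisfies
$$
|T|\le\phi\,n\log_2n=\frac w{12}\,,
$$
and every component of $G-T$ is a $\phi$-expander.

The faces of $G$ have length at most $6$, so those adjacent to $T$ have total
length at most $12|T|\le w$. By Proposition~\ref{pr:removal}, we pass from $G$ to
$G-T$ using curves of length $O(w)$ and of total length
$O\big(w^{3/2}\lambda\big)=O\big(n^{3/2}\lambda\big)$. All faces of $G-T$ have
length at most $w$.

Now apply Proposition~\ref{pr:expander} to each component of $G-T$. If the
components have $v_1,v_2,\dots$ vertices, then $\sum_iv_i^{3/2}\le n^{3/2}$. So
we reach a graph without edges using curves of length $O(w)$ and of total length
$O\big(n^{3/2}\lambda\big)$. Adding the faces of $G$, whose total length is at
most $6n$, gives the required decomposition. Theorem~\ref{th:ribbon} is proved,
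and with it Theorem~\ref{th:main}.

\subsection{Proof of Theorem~\ref{th:cheeger}}
\label{ss:cheeger}

In this section constants may depend on $\iota$ and $\eta$, and we may assume
that $\iota\le1$. Choose a maximal $\iota/10$-separated set in $X$. Let $G_0$ be
the graph of its Delaunay decomposition, with every cell cut into triangles by
diagonals. It has $O(g)$ vertices, its degrees are bounded by a constant
$\Delta$, and its edges have length at most $\iota/5$.

The Voronoi cells have areas bounded above and below by positive constants. Each
side of a Voronoi cell has length at most $\iota/5$ and is dual to an edge of
$G_0$. Applying the Cheeger inequality to unions of Voronoi cells, we see that
$G_0$ is a $\phi_0$-expander for a constant $\phi_0>0$.

Let $G$ be obtained from $G_0$ by replacing vertices with polygons, as in
Lemma~\ref{lm:reduction}. We check that $G$ is also an expander. Let $U$ be a
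set of at most half of the vertices of $G$, joined to its complement by $x$
edges. At most $x$ polygons meet both $U$ and its complement. Let $U_0$ be the
set of vertices of $G_0$ whose whole preimage lies in $U$. Then $U_0$ and its
complement both have at least $|U|/\Delta-x$ elements, and they are joined by at
most $(1+\Delta)x$ edges. Hence
$$
(1+\Delta)\,x\ \ge\ \phi_0\,\big(|U|/\Delta-x\big)\,,
$$
and $G$ is a $\phi$-expander for a constant $\phi\in(0,1]$.

Apply Proposition~\ref{pr:expander} to $G$, with $n=O(g)$ and with $w$ a
sufficiently large constant multiple of $(n\log n)^{3/4}$. Converting the
resulting decomposition into a geodesic pants decomposition as in
Section~\ref{ss:hyperbolic} proves Theorem~\ref{th:cheeger}.

\end{document}
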